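\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{Explicit Codes for Deletions and Absorptions\\ with Redundancy below $\frac{7t}{4}\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A code of length $n$ that corrects a fixed number $t$ of deletions needs about $t\log n$ redundant symbols, and the Gilbert--Varshamov argument gives about $2t\log n$. For general $t$, the smallest coefficient in the literature is $2t-1$, with or without efficient algorithms.

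We give explicit codes that beat the Gilbert--Varshamov redundancy by a constant factor. For every fixed $t$, $q\ge2$ and $\varepsilon>0$, we construct $q$-ary codes with redundancy at most $(\kappa_t+\varepsilon)\log_q n$, where $\kappa_t=2t-\lfloor (t+1)^2/4\rfloor/(t+1)<7t/4$. Encoding and decoding are deterministic and take polynomial time. The coefficient is smaller than $2t-1$ for every $t\ge4$.

The codes correct any $t$ bounded substring replacements that each change the length by one. This covers insertions, deletions, absorptions, contractions, and all their mixtures.
\end{abstract}

\section{Introduction}

Synchronization errors occur in DNA-based storage, in file synchronization, and in models of communication through nerve cells. For the last of these, Ye and Elishco \cite{YE} introduced the \emph{absorption}: two adjacent symbols $a,a'$ of $\Sigma_q=\{0,\dots,q-1\}$ are replaced by $\min\{a+a',q-1\}$, or the last symbol is lost. They constructed $t$-absorption correcting codes with redundancy $(4t-1+o(1))\log_q n$ and asked for further constructions, bounds and efficient encoders. They also showed that \emph{contractions}, in which the sum is taken modulo $q$, are equivalent to deletions. Their questions thus lead to a basic problem about synchronization errors: what is the least coefficient of $\log_q n$ in the redundancy of an efficient code that corrects $t$ of them?

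For deletions, Levenshtein \cite{Lev} showed that the optimal coefficient lies between $t$ and $2t$. His upper bound is a greedy argument of Gilbert--Varshamov (GV) type, and Alon \emph{et al.} \cite{ABGHK} improved its second-order term. Efficient constructions \cite{BGZ,CJLW,SB} reached the coefficient $4t-1$ in general \cite{SPCH}, and $4$ for $t=2$ \cite{GH}. The coefficient $2t$ was recently attained explicitly in \cite{BWHV,GSY,XC}. The closest earlier work is that of En Gad, who obtained $2t-1$, first existentially \cite{EG1} and then explicitly \cite{EG2}. His codes correct bounded substring edits, so they also correct absorptions. Whether a smaller coefficient is possible is left open in \cite{EG2}.

In this paper the saving over $2t$ grows linearly with $t$. Fix $k\ge1$. A \emph{$k$-indel} replaces a substring $u$ by a word $v$, where $|u|,|v|\le k$ and $|u|-|v|=\pm1$. Insertions and deletions are $1$-indels. Absorptions and contractions are $2$-indels. Let
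\[
\kappa_t=2t-\frac{\lfloor (t+1)^2/4\rfloor}{t+1}<\frac{7t}{4}.
\]

\begin{theorem}\label{thm:main}
Fix integers $q\ge2$ and $k,t\ge1$, and a real $\varepsilon>0$. For every sufficiently large $n$ there is a code in $\Sigma_q^n$ that corrects any sequence of at most $t$ $k$-indels and has redundancy at most $(\kappa_t+\varepsilon)\log_q n$. It is encoded and decoded by deterministic algorithms that run in time polynomial in $n$.
\end{theorem}

For odd $t$ we have $\kappa_t=(7t-1)/4$. For $t=4,5,7,11$ the coefficient is $6.8,\,8.5,\,12,\,19$, whereas $2t-1$ equals $7,\,9,\,13,\,21$. The theorem gives no improvement for $t\le3$, and it does not reach the lower bound $t$. The degree of the running time is large and depends on $q,k,t,\varepsilon$.

We outline the idea. The GV argument pays separately for each of the $n^{2t}$ words confusable with a word $x$. We attach to $x$ a random \emph{template}, which differs from $x$ by isolated edits of density about $n^{-\delta}$, where $\delta\approx1/4$. Words that share a template are separated by a BCH syndrome of only $t\log_q n$ symbols. We then retain a sparse set of templates. Suppose that $x'$ is confusable with $x$ and uses another template. If the edits between $x'$ and $x$ avoid the places where $x'$ differs from its template, then that template is also a template of $x$, and it is less likely by only a factor $n^{-\delta}$ per edit. We exclude all such $x'$ at once, at a price of $n^{2t\delta}$, by requiring that $x$ have no second retained template of comparable likelihood. The same works if a few of the edits hit those places. In the pairs that remain, many edits hit such places for \emph{both} words, and these pairs are rare enough to be paid for one by one.

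A word has exponentially many templates, so this argument does not by itself give an algorithm. The main technical step replaces the distribution of templates by a weighted list of polynomial size, in a way that nearly preserves likelihood ratios between neighboring words. The list is built by merging and thinning smaller lists along a tree, using short seeds that the encoder can test.

Several ingredients are borrowed. Retaining templates by a shared random threshold comes from random metric partitions and correlated sampling \cite{CKR,KT,LEG}. Merging and thinning lists along a tree is the pattern of Wagner's generalized birthday algorithm \cite{Wag} and of divide-and-conquer sequential Monte Carlo \cite{Lin}. Storing message symbols in the choice among good seeds is the seed recycling of Bui \emph{et al.} \cite{BWHV}; see also \cite{XC}. We also use content-defined cuts \cite{BGZ,CJLW}, repeat-free words \cite{EGYM}, and syndrome compression \cite{SGB}.

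Section~\ref{sec:pre} fixes notation. Section~\ref{sec:templates} studies templates. Section~\ref{sec:codes} constructs the codes and proves Theorem~\ref{thm:main}. Section~\ref{sec:opt} compares the result with the lower bound for absorption channels, and Section~\ref{sec:conc} lists open problems. The weighted lists are constructed in the Appendix.

\section{Preliminary}\label{sec:pre}

Throughout, $q,k,t,\varepsilon$ are fixed and $n$ is sufficiently large. Constants may depend on the fixed parameters, and $\tO(\cdot)$ hides powers of $\ell=\ln n$. ``Polynomial'' means polynomial in $n$. We write $[M]=\{1,\dots,M\}$. The redundancy of $\cC\subseteq\Sigma_q^n$ is $n-\log_q|\cC|$.

From now on, an \emph{edit} is a $k$-indel at a specified place. Let $d(x,y)$ be the least number of edits that turn $x$ into $y$. This is a metric, so a code of minimum distance greater than $2t$ corrects $t$ edits. Moreover,
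\begin{equation}\label{eq:parity}
d(x,y)\equiv |x|-|y|\pmod 2 .
\end{equation}
The distance between two edits of a word, or between an edit and a gap between symbols, is the number of symbols between them.

Write $\kappa=\kappa_t$, and put
\[
b=\Big\lceil\frac{t+1}{2}\Big\rceil\le t,\qquad \delta=\frac{t+1-b}{2(t+1)}\in\Big[\frac16,\frac14\Big].
\]
These values satisfy
\begin{equation}\label{eq:balance}
\kappa=2t-2b\delta,\qquad \kappa-t=2t\delta+(b-1)(1-2\delta).
\end{equation}
Fix a rational $\gamma>0$ with $(4t+5)\gamma<\min\{\varepsilon,1/10\}$. Put
\[
Q=\lceil n^\delta\rceil,\qquad L=5\lceil\log_2 n\rceil,\qquad D=\lceil\ell^2\rceil,\qquad J=2t+\lceil3/\gamma\rceil .
\]
A word is \emph{repeat-free} if its substrings of length $L$ are pairwise distinct.

\begin{definition}
A set of edits of a word is \emph{spread} if they are at distance at least $10D$ from each other and from both ends. Suppose that such an edit $e$ replaces $u$ by $v$, and let $a,a'$ be the $3D$ symbols on its left and on its right. Let $\Gamma(e)$ be the set of all substrings of length $4L$ of $aua'$ and of $ava'$. A spread set is \emph{independent} if its sets $\Gamma(e)$ are pairwise disjoint.
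\end{definition}

\begin{observation}\label{obs:indep}
Every spread set of edits of a repeat-free word is independent.
\end{observation}
\begin{IEEEproof}
Take a common element of $\Gamma(e)$ and $\Gamma(e')$. Break it at the places of the two edits and discard the at most $2k$ new symbols. One of the at most three remaining pieces has length at least $L$. This piece occurs in the word both near $e$ and near $e'$, a contradiction.
\end{IEEEproof}

A \emph{patch of weight $g\ge1$} is a substring of length $O(D)$ together with a sequence of $g$ edits acting inside it. A patch of weight $1$ is just an edit. It is \emph{ordinary} if it is at distance at least $10D$ from both ends of the word. All other patches are \emph{exceptional}.

\begin{lemma}\label{lem:patch}
Let $x\in\Sigma_q^n$.
\begin{enumerate}[(1)]
\item If $d(x,x')\le2t$, then $x'$ is obtained from $x$ by patches of total weight at most $2t$ that are at distance at least $10D$ from each other.
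\item For $g+u\le 2t$, there are $\tO(n^{u+g/2})$ ways to choose $u$ ordinary patches of $x$ and exceptional patches of total weight $g$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
For (1), apply the edits in order. Merge each new edit with all existing patches at distance less than $10D$ from it, together with the symbols in between. For (2), a patch has $\tO(n)$ choices, and only $\tO(1)$ if it is near an end. At most $g/2$ of the exceptional patches have weight at least $2$.
\end{IEEEproof}

The inverses of the patches in (1) turn $x'$ into $x$, and inversion preserves being ordinary. For each unordered pair $\{x,x'\}$ at distance at most $2t$ we fix one such decomposition, the first found by exhaustive search from the lexicographically smaller word.

We will use the following standard hash family.

\begin{lemma}\label{lem:hash}
Let $K$ be a constant, and let $\pi$ be a polynomial-time computable distribution on polynomially many values. There is a family of polynomially many polynomial-time functions on binary strings of length at most $n^2$ with the following property. For a uniformly chosen function, the values at any two distinct strings are within total variation distance $n^{-K}$ of two independent samples from $\pi$.
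\end{lemma}
\begin{IEEEproof}
Let $P$ be a sufficiently large prime of polynomial size. Represent each string $c$ injectively by a polynomial $g_c$ of degree at most $n^2$ over $\F_P$. A seed $(\alpha_0,\alpha_1,\alpha_2)\in\F_P^3$ maps $c$ to $\alpha_1g_c(\alpha_0)+\alpha_2$. For $c\ne c'$, at most $n^2$ values of $\alpha_0$ satisfy $g_c(\alpha_0)=g_{c'}(\alpha_0)$. For any other $\alpha_0$ the two images are independent and uniform. Finally, divide $\F_P$ into intervals whose relative sizes approximate $\pi$.
\end{IEEEproof}

\section{Templates and their syndromes}\label{sec:templates}

\subsection{The distribution of templates}

Let $\mu$ be a power of $1/2$ with $n^{2\gamma-\delta}\le\mu<2n^{2\gamma-\delta}$. Fix an even constant $K_0\ge\max\{2t,4/\gamma\}$. Let $\cF$ be a family of polynomially many functions $f:\Sigma_q^{4L}\to\{0,1\}$ whose values are $K_0$-wise independent and equal to $1$ with probability $\mu$. Polynomials of degree less than $K_0$ over a binary field of size $\Theta(q^{4L})$ give such a family.

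Let $N$ be the power of two in $[2n,4n)$. Given $f\in\cF$ and a word $z$ of length at most $n+2t$, we \emph{cut} $z$ after every substring on which $f$ equals $1$. The resulting \emph{blocks}, followed by empty blocks as needed, are denoted by $z^{1},\dots,z^{N}$.

A \emph{script} for a block $y$ is a set of at most $J$ edits of $y$ at distance at least $D$ from each other and from both ends of $y$. The empty script is always allowed. If some script turns $y$ into $\rho$, let $\Delta(y,\rho)$ be the least size of such a script and put
\[
p(\rho\mid y)=Q^{-\Delta(y,\rho)}/Z(y).
\]
Otherwise put $p(\rho\mid y)=0$. Here $Z(y)\ge1$ makes $p(\cdot\mid y)$ a probability distribution. If $|y|\le2n^{\delta-\gamma}$, then $y$ has $O(n^{-\gamma}Q)$ possible edits, and so
\begin{equation}\label{eq:Z}
Z(y)\le\sum_{\text{scripts }S}Q^{-|S|}\le2 .
\end{equation}

\begin{definition}
A \emph{template} is a tuple $r=(f,r^1,\dots,r^N)$, where $f\in\cF$ and the $r^i$ are words. Using the blocks determined by $f$, we put
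\[
p(r\mid z)=\frac1{|\cF|}\prod_{i=1}^Np(r^i\mid z^i),\qquad \Delta(z,r)=\sum_{i=1}^N\Delta(z^i,r^i).
\]
A \emph{script from $z$ to $r$} is a union of scripts turning each $z^i$ into $r^i$. When $p(r\mid z)>0$, we write $S(z,r)$ for the one that uses the lexicographically first smallest script in every block. The pair $(z,r)$ is \emph{regular} if $p(r\mid z)>0$ and, for every $i$, we have $|z^i|\le n^{\delta-\gamma}$ and $\Delta(z^i,r^i)\le J-2t$.
\end{definition}

\begin{lemma}\label{lem:regular}
Let $x\in\Sigma_q^n$ be repeat-free and let $r\sim p(\cdot\mid x)$. With probability $1-O(1/n)$, all blocks of $x$ have length at most $n^{\delta-\gamma}$. Given such an $f$, each event $\Delta(x^i,r^i)>J-2t$ has probability $O(n^{-3})$.
\end{lemma}
\begin{IEEEproof}
If $X$ is a sum of $K_0$-wise independent indicators with mean $\bar X\ge1$, then $\Pr(X=0)=O(\bar X^{-K_0/2})$ by the moment inequality of \cite{BR}. A long block forces $f$ to vanish on $\lceil n^{\delta-\gamma}/2\rceil$ consecutive substrings of length $4L$, and these are distinct. Here $\bar X\ge n^\gamma/2$, so the probability is $O(n^{-2})$ for each starting position. The second probability is at most $\sum_{j>J-2t}O(n^{-\gamma})^j$.
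\end{IEEEproof}

\subsection{Words with a common template}

Let $x\in\Sigma_q^n$ and $p(r\mid x)>0$. The word $\bar r=r^1\cdots r^N$ has length $O(n)$, so $O(n)$ words are at distance $1$ from it. Fix a sufficiently large field $\F$ of characteristic two with $n\le|\F|=O(n)$. Assign distinct nonzero elements of $\F$ to these words, in lexicographic order. The \emph{label} $\alpha(e)$ of an edit $e$ of $\bar r$ is the element assigned to the word that $e$ produces.

Inverting $S(x,r)$ gives a set $E$ of edits that turns $\bar r$ into $x$. Define
\[
\Syn_r(x)=\Big(\sum_{e\in E}\alpha(e),\ \sum_{e\in E}\alpha(e)^3,\ \dots,\ \sum_{e\in E}\alpha(e)^{2t-1}\Big)\in\F^t .
\]

\begin{lemma}\label{lem:syn}
Let $x,x'\in\Sigma_q^n$ be distinct repeat-free words with $d(x,x')\le2t$. If $p(r\mid x)>0$ and $p(r\mid x')>0$, then $\Syn_r(x)\ne\Syn_r(x')$.
\end{lemma}
\begin{IEEEproof}
Let $E,E'$ be the two sets of edits of $\bar r$. Fix a sequence of at most $2t$ edits from $x$ to $x'$. An edit \emph{meets} a substring if it replaces one of its symbols or inserts between two of them. An \emph{anchor} is a substring of $\bar r$ of length $L+1$ that is met by no edit of $E\cup E'$, and whose copy in $x$ is met by no edit of the sequence.

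Within each of $E$ and $E'$, edits are at distance at least $D$. Hence between two consecutive edits of $E$, or of $E'$, there is a stretch of length at least $D/3$ that no edit of $E\cup E'$ meets. The sequence meets at most $2t(k+1)$ disjoint substrings of $x$. Since $D/L\to\infty$, the stretch contains an anchor. Choose one anchor for each such consecutive pair, and split $\bar r$, $x$ and $x'$ after the first symbol of each chosen anchor. This gives corresponding pieces $\bar r_j,x_j,x'_j$. Each $\bar r_j$ contains at most one edit of $E$ and at most one of $E'$.

The sequence carries the copy of an anchor in $x$ to an occurrence of it in $x'$. As $x'$ is repeat-free, this occurrence is the copy that comes from $\bar r$. The sequence therefore acts on each piece separately, and
\[
\sum_j d(x_j,x'_j)\le2t .
\]

If $x_j=x_j'$, then the piece has either no edit or two edits with the same label. It contributes nothing to $\Syn_r(x)-\Syn_r(x')$. Suppose that $x_j\ne x'_j$. If the piece has one edit, it contributes one label, and $d(x_j,x_j')\ge1$. If it has two edits, it contributes two distinct labels. In that case $|x_j|\equiv|x'_j|\pmod2$, so $d(x_j,x_j')\ge2$ by \eqref{eq:parity}. Thus between $1$ and $2t$ labels contribute in total.

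Edits in different pieces have different labels. Indeed, an anchor lies between them. The left edit shifts this anchor by one position and the right edit does not move it. If the two edits produced the same word, the anchor would be constant, which is impossible in the repeat-free word $x$.

The difference of the syndromes thus consists of the odd power sums of between $1$ and $2t$ distinct nonzero elements. If these sums vanished, then by squaring the power sums of all orders $1,\dots,2t$ would vanish. This contradicts the nonsingularity of the Vandermonde matrix.
\end{IEEEproof}

\begin{remark}
The use of \eqref{eq:parity} in this proof is the reason that Theorem~\ref{thm:main} counts a substitution as two edits.
\end{remark}

\subsection{Passing a template to a neighbor}

Let $S$ be a script from $z$ to $r=(f,r^1,\dots,r^N)$, and let $e$ belong to a spread set of edits of $z$. We call $e$ \emph{marked} if $f$ equals $1$ somewhere on $\Gamma(e)$. We say that $(f,S)$ \emph{spoils} $e$ if $e$ is marked or is within distance $2D$ of an edit of $S$.

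\begin{lemma}\label{lem:transfer}
Let $(x,r)$ be regular, with $x\in\Sigma_q^n$. Let $z$ be obtained from $x$ by a spread set of $v\le2t$ edits, none of which is spoiled by $(f,S(x,r))$. Then $z^i=x^i$ for all but at most $v$ indices, and all blocks of $z$ have length at most $2n^{\delta-\gamma}$. The edits of $S(x,r)$ and the inverses of the $v$ edits form a script from $z$ to $r$ of size $\Delta(x,r)+v$.
\end{lemma}
\begin{IEEEproof}
An unmarked edit neither creates nor destroys a cut, and no cut lies within distance $2D$ of it. The $v$ edits are also at distance more than $2D$ from each other and from $S(x,r)$. So the distance conditions for a script hold. Regularity gives the bounds on the length of each block and on the number of edits in it.
\end{IEEEproof}

The next lemma says that spoiled edits are rare. The script in Lemma~\ref{lem:transfer} need not be a smallest one, so we state the bound in a weighted form. For a spread set $W$ of edits of $z$, let
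\[
\varphi_{z,W}(r)=\max_S\,Q^{\Delta(z,r)-|S|}\in[0,1],
\]
where $S$ ranges over the scripts from $z$ to $r$ such that $(f,S)$ spoils every edit of $W$. We put $\varphi_{z,W}(r)=0$ if there is no such script, or if some block of $z$ is longer than $2n^{\delta-\gamma}$.

A function on the support of $p(\cdot\mid z)$ is \emph{local} if, for each fixed $f$, it depends on at most $2t$ of the words $r^i$.

\begin{lemma}\label{lem:rare}
If $W$ is independent and $|W|=u\le2t$, then $\varphi_{z,W}$ is local and
\[
\sum_rp(r\mid z)\,\varphi_{z,W}(r)=\tO(\mu^u).
\]
\end{lemma}
\begin{IEEEproof}
Fix $f$ such that no block is longer than $2n^{\delta-\gamma}$. An unmarked edit can be spoiled only by a script edit in its own block. In the blocks without unmarked edits of $W$, the maximum is attained by a smallest script. This proves locality.

Suppose that the block $z^i$ contains $u_i\ge1$ unmarked edits of $W$. A script that spoils them contains $u_i$ distinct edits, each taken from a prescribed set of size $O(D)$. Since $p(r^i\mid z^i)\le Q^{-\Delta(z^i,r^i)}$, the factor that this block contributes to the expectation is at most $\sum Q^{-|S|}$, summed over such scripts. By \eqref{eq:Z}, this is at most $2\,(O(D)/Q)^{u_i}=\tO(\mu^{u_i})$.

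Finally, the sets $\Gamma(e)$ are disjoint and have size $O(D)$. So any given $u'$ edits of $W$ are all marked with probability $\tO(\mu^{u'})$. Summing over the possible sets of marked edits completes the proof.
\end{IEEEproof}

\section{Codes correcting multiple errors}\label{sec:codes}

This section has three parts. We first state the result that replaces $p(\cdot\mid z)$ by a short weighted list. We then define a code for each choice of seeds. Finally, we let the encoder choose the seeds.

\subsection{Short lists of candidates}

We will work with binary strings $c$ of length at most $n^2$, called \emph{candidates}. Each candidate specifies a template $r(c)$. A \emph{weight function} assigns a rational number $w(z,c)\in[0,1]$ to each candidate and each word of length at most $n+2t$. It vanishes whenever $p(r(c)\mid z)=0$.

\begin{definition}\label{def:stable}
Let $x\in\Sigma_q^n$ and $r=r(c)$. The pair $(x,c)$ is \emph{stable} if $x$ is repeat-free, $w(x,c)>0$, the pair $(x,r)$ is regular, and
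\begin{equation}\label{eq:stable}
w(x,c)\le n^{\gamma}\,Q^{\Delta(z,r)-\Delta(x,r)}\,w(z,c)
\end{equation}
for every $z$ obtained from $x$ as in Lemma~\ref{lem:transfer}.
\end{definition}

\begin{theorem}\label{thm:lists}
There are a number $R=O(\ell^2)$ and a set $\Omega$ of polynomially many seeds such that each sequence $(\omega_1,\dots,\omega_R)\in\Omega^R$ determines a polynomial-time computable weight function $w$, with the following properties.

Let $x\in\Sigma_q^n$ be repeat-free. A deterministic polynomial-time test, given $x$ and previously accepted seeds $\omega_1,\dots,\omega_{j-1}$, accepts at least a fraction $1-1/n$ of the seeds $\omega_j$. If all $R$ seeds are accepted, then for every $z$ with $d(x,z)\le2t$:
\begin{enumerate}[(a)]
\item the candidates with $w(z,c)>0$ can be listed in polynomial time;
\item every local function $\varphi$ with values in $[0,1]$ satisfies
\[
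\sum_cw(z,c)\,\varphi(r(c))\le\sum_rp(r\mid z)\,\varphi(r)+n^{-3t};
\]
\item the candidates $c$ for which $(x,c)$ is stable satisfy $\sum_c w(x,c)\ge n^{-\gamma}$.
\end{enumerate}
\end{theorem}

The proof is given in the Appendix. Taking $\varphi=1$ in (b) shows that $\sum_cw(z,c)\le2$. Together with Lemma~\ref{lem:rare}, part (b) also gives
\begin{equation}\label{eq:rare}
\sum_cw(z,c)\,\varphi_{z,W}(r(c))=\tO\big(n^{(2\gamma-\delta)|W|}\big)
\end{equation}
for every independent set $W$ of at most $2t$ edits of $z$.

\subsection{A basic construction}

Fix $\omega_1,\dots,\omega_R$, and put
\[
\Lambda=\big\lceil n^{\kappa-t+(4t+2)\gamma}\big\rceil,\qquad G=\Lambda|\F|^t=\Theta\big(n^{\kappa+(4t+2)\gamma}\big).
\]
A last seed $\omega_*\in\Omega_*$ selects a function
\[
c\mapsto(U(c),a(c))\in\{1/M,2/M,\dots,1\}\times\F^t
\]
from the family of Lemma~\ref{lem:hash} for the uniform distribution. Here $M$ is a large polynomial. A stable pair $(x,c)$ is a \emph{claim} if
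\[
U(c)\le w(x,c)/\Lambda\qquad\text{and}\qquad a(c)=\Syn_{r(c)}(x).
\]

Consider two claims $(x,c)$ and $(x',c')$ with $1\le d(x,x')\le2t$, and the fixed patch decomposition of $\{x,x'\}$. Let $g$ be the total weight of its exceptional patches. Let $\nu$ be $g$ plus the number of ordinary patches that, as edits of $x$, are spoiled by the function $f$ of $r(c)$ and the script $S(x,r(c))$. Define $\nu'$ in the same way from $(x',c')$. We say that $(x',c')$ \emph{defeats} $(x,c)$ if
\[
\nu'<b\qquad\text{or}\qquad\nu\ge b .
\]
The code is
\[
\cC(\omega_1,\dots,\omega_R,\omega_*)=\{x\in\Sigma_q^n:\ \text{some claim }(x,c)\text{ is not defeated}\}.
\]

\begin{theorem}\label{thm:basic}
For all seeds, this code has minimum distance greater than $2t$. Suppose that $x$ is repeat-free and that $\omega_1,\dots,\omega_R$ are accepted for $x$. Then membership of $x$ can be decided in polynomial time, and $x$ belongs to the code for at least a fraction $n^{-\kappa-(4t+4)\gamma}$ of the seeds $\omega_*$.
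\end{theorem}
\begin{IEEEproof}
If $(x',c')$ does not defeat $(x,c)$, then $\nu<b$, and so $(x,c)$ defeats $(x',c')$. This proves the distance bound. To decide membership, list the candidates of all words within distance $2t$ of $x$. Stability, claims and defeats can then be checked by exhaustive search.

Now choose $\omega_*$ uniformly. We will add up polynomially many probabilities, each concerning at most two candidates. Choose $M$ and the accuracy in Lemma~\ref{lem:hash} so that treating the values as pairwise independent, with $U(c)$ uniform on $[0,1]$, causes a total error of at most $n^{-10t}$.

A stable pair $(x,c)$ is a claim with probability $w(x,c)/G$. By Theorem~\ref{thm:lists} and inclusion--exclusion, $x$ has a claim with probability at least $n^{-\gamma}/G-4/G^2$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\Pr(x\text{ has a defeated claim})=\tO(n^{-2\gamma}/G).
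\end{equation}
Suppose that $(x',c')$ defeats $(x,c)$. By Lemma~\ref{lem:syn} we have $c\ne c'$, so their hash values are independent. There are two cases.

\smallskip
\noindent\textbf{Case (1): $\nu'<b$.}
Write $r'=r(c')$. Let $u$ ordinary patches be spoiled for $(x',c')$, and let the other $v$ be unspoiled. Then $g+u\le b-1$ and $v\le2t-g-u$. Apply the $v$ unspoiled edits to $x'$ and call the result $z$. Equivalently, $z$ is obtained from $x$ by the exceptional patches and the $u$ spoiled ones. Let $W$ be the set of $u$ edits of $z$ that undo the spoiled patches. Their sets $\Gamma(e)$ are the same as in $x'$, so $W$ is independent by Observation~\ref{obs:indep}. By Lemma~\ref{lem:patch}, for given $g,u$ there are only $\tO(n^{u+g/2})$ possible pairs $(z,W)$. In particular, the $v$ unspoiled edits need not be counted.

Lemma~\ref{lem:transfer} gives a script from $z$ to $r'$ of size $\Delta(x',r')+v$. This script still spoils every edit of $W$, so
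\[
\varphi_{z,W}(r')\ge Q^{\Delta(z,r')-\Delta(x',r')-v}.
\]
Since $(x',c')$ is a claim, \eqref{eq:stable} yields
\[
U(c')\le\frac{w(x',c')}{\Lambda}\le\frac{n^\gamma Q^{2t-g-u}}{\Lambda}\,w(z,c')\,\varphi_{z,W}(r(c')).
\]
The right-hand side does not involve $x'$. Sum it over $c'$ using \eqref{eq:rare}, and then over $(z,W)$. The result is $\tO(n^{\lambda}/\Lambda)$, where
\begin{align*}
\lambda&=\gamma+(2t-g-u)\delta+u(2\gamma-\delta)+u+g/2\\
&=2t\delta+(u+g/2)(1-2\delta)+(2u+1)\gamma\ \le\ \kappa-t+(2t+1)\gamma
\end{align*}
by \eqref{eq:balance}. So this sum is $\tO(n^{-2\gamma})$. Multiplying by $\sum_cw(x,c)/G\le2/G$ bounds the probability of this case by $\tO(n^{-2\gamma}/G)$.

\smallskip
\noindent\textbf{Case (2): $\nu\ge b$ and $\nu'\ge b$.}
For a given $g$, Lemma~\ref{lem:patch} leaves $\tO(n^{2t-g/2})$ choices of a repeat-free $x'$. Fix one, and put $u=\max\{b-g,0\}$. There is a set $W$ of $u$ ordinary patches with $\varphi_{x,W}(r(c))=1$, and likewise for $(x',c')$. There are $O(1)$ choices of these sets, and all are independent. By \eqref{eq:rare}, applied to $x$ and to $x'$, two such claims exist with probability $\tO(n^{2u(2\gamma-\delta)}/G^2)$. Since $2\delta\le1/2$, we have $g/2+2u\delta\ge2b\delta$. The probability of this case is therefore
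\[
\tO\big(n^{2t-2b\delta+4t\gamma}/G^2\big)=\tO\big(n^{\kappa+4t\gamma}/G^2\big)=\tO(n^{-2\gamma}/G).
\]
This proves \eqref{eq:goal}.
\end{IEEEproof}

\subsection{An efficient encoder and decoder}

The encoder will choose seeds for which its word lies in the basic code, and append them. By seed recycling \cite{BWHV}, only the rarity of good seeds costs redundancy, and their length does not. We need two routine lemmas. Let $\beta=0^{2t}(10^{2t})^{2tk+1}$ and $n_0=n-|\beta|$.

\begin{lemma}\label{lem:mask}
There is an explicit list $\Omega_0$ of polynomially many words in $\{0,1\}^{n_0}$ with the following property. For every $y\in\Sigma_q^{n_0}$, the word $(y+\omega_0)\beta$ is repeat-free for at least a fraction $1-1/n$ of the $\omega_0\in\Omega_0$. Addition is coordinatewise modulo $q$.
\end{lemma}
\begin{IEEEproof}
By \cite{NN}, one can construct in polynomial time a list on which every nonempty parity of the coordinates has bias at most $n^{-4}$. Let $L_0=4\lceil\log_2n\rceil$. Equality of two given length-$L_0$ substrings of $y+\omega_0$ prescribes $L_0$ linearly independent parities of $\omega_0$. This has probability at most $2^{-L_0}+n^{-4}\le2n^{-4}$. Take a union bound over the pairs, and note that $L\ge L_0+|\beta|$.
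\end{IEEEproof}

\begin{lemma}\label{lem:tag}
For words $s$ of a given length $n_1=O(\ell^4)$ there is a polynomial-time computable suffix $\mathrm{tag}(s)$ of fixed length $O(\ln\ell)$ with the following property. If $x,x'\in\Sigma_q^n$ both end with $\beta$ and
\[
d\big(x\,s\,\mathrm{tag}(s),\ x's'\,\mathrm{tag}(s')\big)\le2t,
\]
then $s=s'$ and $d(x,x')\le2t$.
\end{lemma}
\begin{IEEEproof}
We use syndrome compression \cite{SGB}. Put $t'=2t(k+2)$ and read words as integers in base $q$. Only $\ell^{O(1)}$ words $s'\ne s$ of length $n_1$ share a subsequence of length $n_1-t'$ with $s$. Each difference $s-s'$ has $O(n_1)$ prime divisors. Hence the least prime $P$ dividing none of these differences is at most $\ell^{O(1)}$. The tag writes $(P,\,s\bmod P)$ with a fixed number of symbols and repeats each symbol $t'+1$ times. This repetition corrects $t'$ deletions.

A sequence of at most $2t$ edits replaces at most $2tk$ original symbols and moves each surviving symbol by at most $2t$ positions. So the restrictions of the two words to any one interval have a common subsequence that omits at most $t'$ symbols. It follows that the tags are equal, and then that $s=s'$.

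Some symbol $1$ of $\beta$ survives. The second word has no other $1$ within $2t$ positions of this position, so the symbol ends where it started. The edits to its left therefore turn $x$ into $x'$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Denote the prescribed code length by $n_{\rm tot}$, and put $n=n_{\rm tot}-\lceil\ln^4n_{\rm tot}\rceil$. A message consists of a word $y\in\Sigma_q^{n_0}$, some filler symbols, and positive integers $i_0,i_1,\dots,i_R,i_*$ with
\[
i_0\le\lceil(1-1/n)|\Omega_0|\rceil,\qquad i_1,\dots,i_R\le\lceil(1-1/n)|\Omega|\rceil,\qquad i_*\le\big\lceil n^{-\kappa-(4t+4)\gamma}|\Omega_*|\big\rceil .
\]
It is encoded as follows.
\begin{enumerate}[\textbf{Step} 1]
\item Let $\omega_0$ be the $i_0$-th entry of $\Omega_0$ for which $x=(y+\omega_0)\beta$ is repeat-free.
\item For $j=1,\dots,R$, let $\omega_j$ be the $i_j$-th seed accepted for $x$ after $\omega_1,\dots,\omega_{j-1}$.
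\item Let $\omega_*$ be the $i_*$-th seed for which $x\in\cC(\omega_1,\dots,\omega_R,\omega_*)$.
\item Write the indices of all seeds as one word of length $\lceil\log_q(|\Omega_0||\Omega|^R|\Omega_*|)\rceil=O(\ell^3)$. Append the filler symbols to obtain $s$, and output $x\,s\,\mathrm{tag}(s)$. The number of filler symbols is chosen so that the output has length $n_{\rm tot}$.
\end{enumerate}
By Lemma~\ref{lem:mask} and Theorems~\ref{thm:lists} and~\ref{thm:basic}, the required seeds exist and can be found in polynomial time by trying all seeds.

From a codeword we read the seeds and the filler, recover $y$, and recompute the ranks $i_0,\dots,i_*$ in order. So the encoder is injective. Stopping at the first failed test, and re-encoding at the end, also recognizes codewords in polynomial time.

Suppose that two codewords are at distance at most $2t$. By Lemma~\ref{lem:tag} they have the same $s$, and their first parts satisfy $d(x,x')\le2t$. Both $x$ and $x'$ then lie in the same basic code, so $x=x'$. Thus the minimum distance exceeds $2t$. The decoder tests the $O(n^t)$ words within distance $t$ of the received word and inverts the unique codeword among them.

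Counting messages, the redundancy is at most
\[
(\kappa+(4t+4)\gamma)\log_qn+O(R/n)+O(\ln\ell)\le(\kappa+\varepsilon)\log_qn_{\rm tot}-1 .
\]
Representing messages by $q$-ary words, through mixed-radix conversion, costs at most one more symbol.
\end{IEEEproof}

\section{Absorption channels and the distance from optimality}\label{sec:opt}

A pattern of $t$ absorptions or contractions in the sense of \cite{YE} is a sequence of $t$ $2$-indels. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}
For all fixed $q\ge2$ and $t\ge1$ and all large $n$, there are $q$-ary codes of length $n$ that correct $t$ absorptions, or $t$ contractions, with redundancy less than $\frac{7t}{4}\log_qn$. They have deterministic polynomial-time encoders and decoders.
\end{corollary}

The lower bound in \cite{YE} treats one absorption, by reduction to the deletion of a zero. Combining that reduction with Levenshtein's packing argument \cite{Lev} covers every $t$.

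\begin{proposition}
Every $t$-absorption correcting code in $\Sigma_q^n$ has redundancy at least $t\log_qn-O(1)$.
\end{proposition}
\begin{IEEEproof}
Count the occurrences of $10$ in disjoint pairs of positions. By the Chernoff bound, all but $q^ne^{-\Omega(n)}$ words have at least $n/(4q^2)$ runs of zeros. Deleting a zero is an absorption. Deleting one zero from each of $t$ runs gives different words for different sets of runs. So each such codeword has $\Omega(n^t)$ possible outputs in $\Sigma_q^{n-t}$. These sets of outputs are disjoint, and hence the code has size $O(q^n/n^t)$.
\end{IEEEproof}

For absorptions, as for deletions, the redundancy of our codes is thus within a factor $7/4$ of the optimum.

\section{Conclusion}\label{sec:conc}

We constructed codes with polynomial-time encoding and decoding whose redundancy is smaller than the Gilbert--Varshamov redundancy by a constant factor. They work over every fixed alphabet, for all bounded replacements that change the length by one. The following problems are not resolved here:
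\begin{itemize}
\item closing the gap between the coefficients $t$ and $\kappa_t$;
\item obtaining such a saving over every alphabet when a substitution counts as one error;
\item making the degree of the running time independent of $t$ and $\varepsilon$.
\end{itemize}

\appendices
\section{Proof of Theorem~\ref{thm:lists}}

A template has $N$ independent parts once $f$ is fixed. We combine lists for these parts along a binary tree, and thin the list at each node with a hash function. A sharp threshold would not work, since one edit would push a typical candidate past the threshold at some node. We use a soft threshold, which passes small changes of log-likelihood almost unchanged. An edit changes the log-likelihood by about $\ln Q$, which is not small. We therefore first split this change into $O(\ell)$ bounded steps, by revealing each part of the template through noisy bits.

The constants $c_0,B,A,c_1,c_2$ below are chosen in this order, each sufficiently large.

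\subsection{Revealing a template in stages}

Choose $c_0$ so that every nonzero $p(\rho\mid y)$, for $|y|\le n+2t$, is at least $n^{-c_0}$. Let $m=\lfloor B\ell\rfloor-1$. Let $\cH$ be the family of Lemma~\ref{lem:hash} for the uniform distribution on $\{0,1\}^m$, with $K=B$. We apply its functions to $q$-ary words of length $O(n)$, written in binary.

The \emph{ideal experiment} for a word $z$ is the following. Choose $(f,h)\in\cF\times\cH$ uniformly. Independently for each $i\in[N]$, draw $r^i\sim p(\cdot\mid z^i)$, and obtain $o^i\in\{0,1\}^m$ by flipping each bit of $h(r^i)$ independently with probability $1/3$. \emph{Column $i$} is
\[
(y_{i,1},\dots,y_{i,m+1})=(o^i_1,\dots,o^i_m,r^i).
\]
Let $P^z_{i,j}$ be the conditional probability of the entry $y_{i,j}$ given $f$, $h$ and the earlier entries of its column. Write $P(o\mid\rho)$ for the probability that the noise turns $h(\rho)$ into $o$. Then
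\begin{equation}\label{eq:chain}
\tfrac13\le P^z_{i,j}\le\tfrac23\quad(j\le m),\qquad \prod_{j=1}^{m+1}P^z_{i,j}=p(r^i\mid z^i)\,P(o^i\mid r^i).
\end{equation}

Column $i$ is \emph{clear} if $P(o^i\mid\rho)\le n^{-c_0}P(o^i\mid r^i)$ for all $\rho$ with $1\le d(\rho,r^i)\le2J$. Any two words in the support of $p(\cdot\mid z^i)$ are at distance at most $2J$. So for a clear column, Bayes' rule gives
\begin{equation}\label{eq:clear}
\tfrac12\le P^z_{i,m+1}\le1\qquad\text{for every }z\text{ with }p(r^i\mid z^i)>0 .
\end{equation}

In the ideal experiment, a given column fails to be clear with probability at most $n^{-2}$. To see this, fix $r^i$ and $\rho$. Given $h$, the mean of $\sqrt{P(o^i\mid\rho)/P(o^i\mid r^i)}$ is $2\sqrt2/3$ raised to the Hamming distance between $h(\rho)$ and $h(r^i)$. Its mean over $h$ is at most $0.98^m+n^{-B}$. Markov's inequality and a union bound over the $O(n^{2J})$ words $\rho$ prove the assertion when $B$ is large.

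\subsection{Candidates and weights}

Put $\zeta=n^{-6t-2}$ and $\eta=\ln(1+\zeta)$. To \emph{round} a number is to replace it by a multiple of $\eta$ within $\eta$ of it, using a fixed polynomial-time rule that preserves nonnegativity. Exponentials of rounded numbers are rational. All thresholds below are understood to be rounded, which does not affect the estimates. Put
\[
T=A^2\ell,\qquad \sigma=\frac{A\ell}{\ln\ell}.
\]
For $s\in\eta\mathbb Z$ with $|s|\le2T$, let $V(s)$ be $\exp((|s|-T)/\sigma)$, rounded. Then
\begin{equation}\label{eq:V}
|V(s+s')-V(s)|\le 2|s'|V(s)/\sigma+4\eta\qquad\text{when }|s'|\le\sigma .
\end{equation}
Let $\pi(s)$ be the probability distribution proportional to $e^{-V(s)}$ on these values of $s$. Let $V_0\ge0$ be $\ln\big((1-e^{-\eta})\sum_se^{-V(s)}\big)$, rounded. The measure $\pi'(s)=(1-e^{-\eta})e^{-V(s)-V_0}$ satisfies $\|\pi-\pi'\|_1\le\zeta$.

For each $j\in[m+1]$, take a complete binary tree $\mathcal T_j$ with leaves $(i,j)$, $i\in[N]$. Join these trees along a \emph{spine} $v_0,v_1,\dots,v_{m+1}$. The node $v_0$ is a leaf, and the children of $v_j$ are $v_{j-1}$ and the root of $\mathcal T_j$. Let $\theta_1$ be $c_2\ell$, rounded, and let $\theta_2=10\theta_1$. Put $\theta_v=\theta_1$ for spine nodes and $\theta_v=\theta_2$ for all other nodes. Let $M_0=\lceil e^{\theta_2}\rceil$.

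A \emph{candidate} is a labeling of the leaves. It labels $v_0$ by a pair $(f,h)$. It labels $(i,j)$ by an entry $y_{i,j}$ and an auxiliary index in $[M_0]$. Its template is $(f,y_{1,m+1},\dots,y_{N,m+1})$. Only templates of total length $O(n)$ are relevant, so a candidate can be written with at most $n^2$ bits.

The internal nodes are processed in $R=(m+1)(\log_2N+1)$ rounds. For $j=1,\dots,m+1$, there is one round for each internal level of $\mathcal T_j$, from the bottom up, followed by one round for $v_j$. The seed of a round selects a function from Lemma~\ref{lem:hash} for the geometric distribution
\[
\Pr(\tau=i\eta)=(1-e^{-\eta})e^{-i\eta},\qquad i=0,1,2,\dots,
\]
truncated at the value $n$. For a node $v$ of this round, let $\tau_v$ be the value of this function on the labeling of the leaves below $v$. Note that $\tau_v$ does not depend on any word $z$.

Given a word $z$ and a candidate, we assign an \emph{energy} $E_z(v)$ to every node. The energy of $v_0$ is $\ln(|\cF||\cH|)$, rounded. The energy of the leaf $(i,j)$ is $\ln(M_0/P^z_{i,j})$, rounded; it is infinite if $P^z_{i,j}=0$. An internal node $v$ with children $v',v''$ has \emph{score} and energy
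\[
s_v=E_z(v')+E_z(v'')-\tau_v-\theta_v,\qquad
E_z(v)=\begin{cases}\theta_v+s_v+V(s_v)+V_0,&|s_v|\le2T,\\ \infty,&\text{otherwise.}\end{cases}
\]
The weight function is $w(z,c)=e^{-E_z(v_{m+1})}$. Finite energies are at most $\ell^{O(1)}$, so $w$ is computable in polynomial time, and the truncation of $\tau$ plays no role.

The \emph{list} of a node $v$ consists of the labelings of the leaves below $v$ that give $v$ finite energy, with weights $e^{-E_z(v)}$. For $v$ in $\mathcal T_j$, this list depends on the labeling below $v_{j-1}$, which we call the \emph{prefix}. We keep one such list for every prefix in the list of $v_{j-1}$.

Every item in the list of an internal node has weight at most $e^{2T-\theta_v}$. For large $c_2$, the sum $E$ of the energies of its children is at least $\theta_v+2T$. Hence, if $E$ is finite, every score $s$ with $|s|\le 2T$ corresponds to a possible value $\tau_v=E-\theta_v-s\ge0$. For an exactly geometric $\tau_v$ we obtain
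\begin{equation}\label{eq:unbiased}
\E\big[e^{-E_z(v)}\mathbf 1\{s_v=s\}\big]=e^{-E}\pi'(s),\qquad
\Pr\big(E_z(v)<\infty\big)\le e^{-E}e^{\theta_v+2T}.
\end{equation}

\subsection{Testing the seeds}

Extend the ideal experiment by giving every internal node a score with distribution $\pi$, independently of everything else. The test will ensure that the lists imitate this experiment on a polynomial family of statistics.

Let $Y_{i,j}$ be the sum of $V(s_v)$ over the internal nodes of $\mathcal T_j$ above the leaf $(i,j)$. Let $Y_0$ be $9\sigma/A^2$, rounded, and put $Y^+_{i,j}=\max\{Y_{i,j}-Y_0,0\}$. A score is \emph{central} if $|s|\le T-4A\ell$.

Fix $I\subseteq[N]$ with $|I|\le2t$. The \emph{$I$-summary} at a node is defined as follows.
\begin{itemize}
\item At a node $v$ of $\mathcal T_j$, it records two things for each $i\in I$ with $(i,j)$ below or equal to $v$: the entry $y_{i,j}$, and the sum of $V$ over the scores on the path from $(i,j)$ up to $v$.
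\item At $v_j$, it records $(f,h)$ and whether the scores of $v_1,\dots,v_j$ are all central. For each $i\in I$ it also records $y_{i,1},\dots,y_{i,j}$ and $\sum_{j'\le j}Y^+_{i,j'}$.
\end{itemize}
The summary at an internal node is a function of its score and of the summaries at its children. For a given $z$, a summary has at most $n^{c_1}$ possible values. The constant $c_1$ does not depend on $c_2$, because the auxiliary indices are not recorded.

The weights in a list induce a measure on summaries. The \emph{target} at an internal node is the measure on summaries obtained by taking every pair of items of its children, with the product of their weights, and distributing the score according to $\pi'$. At a spine node, the second item is taken from the list belonging to the first. The target can be computed before the seed of the round is chosen.

The seed of a round is \emph{accepted for $x$} if the following two conditions hold for every $z$ with $d(x,z)\le2t$, every node $v$ of the round, every prefix (if $v$ is not on the spine), and every $I$:
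\begin{enumerate}[(T1)]
\item the list of $v$ has at most $e^{2\theta_v}$ items;
\item its measure on $I$-summaries differs from the target by at most $\zeta$ in the norm $\|\cdot\|_1$.
\end{enumerate}
Lists of leaves have polynomial size. So, if the earlier seeds were accepted, the test takes polynomial time. This also proves part (a).

\begin{lemma}\label{lem:faithful}
If the seeds up to the round of $v$ are accepted, then the measure on summaries at $v$ is within $n^{-6t}$, in $\|\cdot\|_1$, of their distribution in the ideal experiment for $z$. For $v$ in $\mathcal T_j$, the ideal distribution is conditioned on the pair $(f,h)$ and the entries in the prefix.
\end{lemma}
\begin{IEEEproof}
Let $\mathrm{err}(v)$ be the largest such distance at $v$. At a leaf, rounding gives $\mathrm{err}(v)\le\zeta$. At an internal node we claim that
\[
1+\mathrm{err}(v)\le(1+\mathrm{err}(v'))(1+\mathrm{err}(v''))(1+3\zeta).
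\]
Inside $\mathcal T_j$, the two child summaries are independent in the ideal experiment, given the prefix. So the claim follows from the triangle inequality for product measures, from $\|\pi-\pi'\|_1\le\zeta$, and from (T2).

At $v_j$, first replace the measure of the root of $\mathcal T_j$ by its ideal distribution, separately for each prefix. This ideal distribution depends on the prefix only through $(f,h)$ and the columns in $I$, hence only through the summary at $v_{j-1}$. We may then replace the measure at $v_{j-1}$ by its ideal distribution, and the same bound results.

There are $O(n\ell)$ nodes, so $\mathrm{err}(v)=O(n\ell\zeta)\le n^{-6t}$.
\end{IEEEproof}

A local function is a sum of $O(n^{2t})$ functions of $I$-summaries at $v_{m+1}$: group the functions $f$ according to the set $I$ on which it depends. So part (b) follows from Lemma~\ref{lem:faithful}.

\begin{lemma}
If the earlier seeds are accepted, then at least a fraction $1-1/n$ of the seeds of a round are accepted.
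\end{lemma}
\begin{IEEEproof}
Fix one instance of the test and write $\theta=\theta_v$. Suppose first that the hash values are exactly geometric and pairwise independent. By Lemma~\ref{lem:faithful}, the pairs of child items have total weight at most $2$. By \eqref{eq:unbiased}, the expected size of the new list is at most $2e^{\theta+2T}$.

Again by \eqref{eq:unbiased}, the mass of each summary value has mean equal to its target mass, which is at most $3$. This mass is a sum of pairwise independent terms in $[0,e^{2T-\theta}]$. Its variance is therefore at most $3e^{2T-\theta}$, and the expected distance in (T2) is at most $2n^{c_1}e^{T-\theta/2}$.

There are only polynomially many pairs of child items. We choose the accuracy in Lemma~\ref{lem:hash} after $c_2$, so that the two bounds on expectations at most double for the actual hash family. By Markov's inequality, the instance fails with probability at most
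\[
4e^{2T-\theta}+4n^{c_1}e^{T-\theta/2}/\zeta\le e^{-\theta/4}
\]
when $c_2$ is large. A spine round has at most $n^{4t+2}$ instances. Any other round has at most $n^{4t+2}e^{2\theta_1}$ instances, and there $\theta=10\theta_1$. In both cases the total failure probability is at most $n^{4t+2}e^{-\theta_1/4}\le1/n$.
\end{IEEEproof}

\subsection{Stability}

It remains to prove part (c). Call a candidate with $w(x,c)>0$ \emph{typical} if the following hold, with scores computed from $x$:
\begin{enumerate}[(i)]
\item all spine scores are central;
\item $(x,r(c))$ is regular and all columns are clear;
\item $\sum_{j}Y^+_{i,j}\le3B\ell$ for every $i\in[N]$.
\end{enumerate}

\begin{lemma}\label{lem:typical}
If all seeds are accepted for $x$, then the typical candidates have total weight at least $n^{-\gamma}$.
\end{lemma}
\begin{IEEEproof}
We first work in the ideal experiment. Sums over the grid $\eta\mathbb Z$ may be replaced by integrals, with negligible error. The integral of $e^{-V}$ is at least $2T/e$, and its part over noncentral scores is at most $8A\ell+2\sigma$. So a score is noncentral with probability at most $14/A$. For large $A$, condition (i) has probability at least $(1-14/A)^{B\ell}\ge n^{-\gamma/2}$.

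The substitution $\xi=e^{(|s|-T)/\sigma}$ gives
\[
\int\big(e^{-V/2}-e^{-V}\big)\,ds\le2\sigma\int_0^\infty\frac{e^{-\xi/2}-e^{-\xi}}{\xi}\,d\xi=2\sigma\ln2 .
\]
Since $e\ln2<2$, it follows that $\E\,e^{V(s)/2}\le1+2\sigma/T$ for $s\sim\pi$. A path in $\mathcal T_j$ has at most $2\ell$ internal nodes. Hence $\E\,e^{Y_{i,j}/2}\le e^{4\sigma/A^2}\le e^{Y_0/2}$, and so $\E\,e^{Y^+_{i,j}/2}\le2$. These variables are independent for different $j$. Thus (iii) fails at a given $i$ with probability at most $2^{B\ell}e^{-3B\ell/2}\le n^{-2}$.

Combine this with Lemma~\ref{lem:regular} and the bound for clear columns. The failure of (ii) or (iii) is covered by $O(N)$ events of total probability $O(1/n)$. Each of them is independent of (i). Its intersection with (i) is determined by an $I$-summary at $v_{m+1}$ with $|I|\le1$, and so is (i) itself. By Lemma~\ref{lem:faithful}, the typical candidates have weight at least
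\[
n^{-\gamma/2}\big(1-O(1/n)\big)-O(Nn^{-6t})\ge n^{-\gamma}.
\]
\end{IEEEproof}

\begin{lemma}\label{lem:typstable}
If $c$ is typical, then $(x,c)$ is stable.
\end{lemma}
\begin{IEEEproof}
We record two consequences of (iii) for large $A$. First, $e^{2Y_0/\sigma}\le1+20/A^2$ and $\exp(2\sum_jY^+_{i,j}/\sigma)\le\ell^{6B/A}\le\sqrt\ell$. Since $\sum_j(e^{a_j}-1)\le e^{\sum_ja_j}-1$ for $a_j\ge0$, every $i$ satisfies
\begin{equation}\label{eq:amp}
e^{2Y_{i,j}/\sigma}\le2\sqrt\ell,\qquad\sum_j\big(e^{2Y_{i,j}/\sigma}-1\big)\le\frac{20B\ell}{A^2}+2\sqrt\ell .
\end{equation}
Second, every internal node of every $\mathcal T_j$ has $V(s_v)=O(\ell)$. Hence $|s_v|\le T+2\sigma\ln\ell\le2T-\sigma$.

Let $r=r(c)$, and let $z$ be as in Definition~\ref{def:stable}. By Lemma~\ref{lem:transfer}, $p(r\mid z)>0$, and the blocks of $z$ differ from those of $x$ only on a set $I$ of at most $2t$ indices. Write $\partial(v)=E_z(v)-E_x(v)$, and write $\partial_{i,j}$ for its value at the leaf $(i,j)$. We have $\partial(v_0)=0$, and $\partial_{i,j}=0$ for $i\notin I$. For $i\in I$, equations \eqref{eq:chain}, \eqref{eq:clear} and \eqref{eq:Z} give
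\begin{equation}\label{eq:leaves}
|\partial_{i,j}|\le1,\qquad\sum_j\partial_{i,j}\le\big(\Delta(z^i,r^i)-\Delta(x^i,r^i)\big)\ln Q+1 .
\end{equation}

The values $\tau_v$ are the same for $x$ and $z$. So the score of an internal node changes by $\partial(v')+\partial(v'')$. Consider a node of $\mathcal T_j$ where this change is at most $\sigma$ in absolute value. Its energy stays finite, and \eqref{eq:V} gives
\[
\partial(v)=(1+\vartheta_v)\big(\partial(v')+\partial(v'')\big)+O(\eta),\qquad|\vartheta_v|\le2V(s_v)/\sigma .
\]
Only the $O(\ell)$ nodes above the leaves in $I$ are affected. Along any part of the path above $(i,j)$, the product of the factors $1+\vartheta_v$ differs from $1$ by at most $e^{2Y_{i,j}/\sigma}-1$. By \eqref{eq:amp} and induction on the height, every score in $\mathcal T_j$ changes by at most $4t\sqrt\ell+1\le\sigma$. So the displayed relation holds at all its internal nodes.

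Let $\partial_j$ be the value of $\partial$ at the root of $\mathcal T_j$. Expanding the relation and using \eqref{eq:amp}, we get
\begin{equation}\label{eq:roots}
\sum_j\Big|\partial_j-\sum_{i\in I}\partial_{i,j}\Big|\le2t\Big(\frac{20B\ell}{A^2}+2\sqrt\ell\Big)+o(1)\le\frac{\gamma\ell}{2}
\end{equation}
for large $A$. In particular, $\sum_j|\partial_j|\le2tB\ell+\gamma\ell/2\le A\ell-1$.

We finish along the spine, showing by induction that
\[
|\partial(v_j)-\partial(v_{j-1})-\partial_j|\le2\ell^{-3}.
\]
By the induction hypothesis, the score of $v_j$ changes by at most $A\ell$. By (i), its values for $x$ and for $z$ both have absolute value at most $T-3A\ell$. At such scores $V\le\ell^{-3}+\eta$, which proves the step.

Summing over $j$ and using \eqref{eq:leaves} and \eqref{eq:roots}, we obtain
\[
\ln\frac{w(x,c)}{w(z,c)}=\partial(v_{m+1})\le\big(\Delta(z,r)-\Delta(x,r)\big)\ln Q+2t+\frac{\gamma\ell}{2}+o(1).
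\]
For large $n$ this implies \eqref{eq:stable}.
\end{IEEEproof}

Lemmas~\ref{lem:typical} and~\ref{lem:typstable} give part (c). This completes the proof of Theorem~\ref{thm:lists}.

\end{document}
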